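\documentclass[11pt]{amsart}
\usepackage{amsmath, amsthm, amsfonts, amssymb}

\newtheorem{theo}{Theorem}[section]
\newtheorem*{theoremA}{Theorem A}
\newtheorem*{theoremB}{Theorem B}
\newtheorem*{theoremC}{Theorem C}
\newtheorem{lem}[theo]{Lemma}
\newtheorem{prop}[theo]{Proposition}
\newtheorem{claim}[theo]{Claim}
\theoremstyle{definition}
\newtheorem*{assumption}{Assumption A}

\newcommand{\C}{\mathbf{C}}
\newcommand{\Z}{\mathbf{Z}}
\newcommand{\F}{\mathbf{F}}
\newcommand{\T}{\mathbf{T}}
\newcommand{\E}{\mathbf{E}}
\newcommand{\Mat}{\mathbf{M}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cU}{\mathcal{U}}
\newcommand{\ovt}{\mathbin{\bar{\otimes}}}
\newcommand{\Id}{\operatorname{Id}}
\newcommand{\Ad}{\operatorname{Ad}}
\newcommand{\Aut}{\operatorname{Aut}}
\newcommand{\Hom}{\operatorname{Hom}}
\newcommand{\Tr}{\operatorname{Tr}}
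\newcommand{\ran}{\operatorname{ran}}

\begin{document}

\title[Subfactors which remember the free group]{Subfactors of the free group factor which remember the free group}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
The free group factors $L(\F_n)$ are all isomorphic. We show that a single generic subfactor is enough to recover the free group. Let $H < \F_n$ be generated by $k > n \geq 2$ long random words. With probability tending to $1$, the inclusion $L(H) \subset L(\F_n)$ is ${\rm W^*}$-superrigid among torsion-free groups: every isomorphism onto an inclusion $L(\Sigma) \subset L(\Lambda)$, with $\Lambda$ torsion-free, comes from an isomorphism of pairs of groups, up to a character and an inner automorphism. In particular, the inclusion determines $n$ and $k$. Moreover, its amplifications are pairwise non-isomorphic.
\end{abstract}

\subjclass[2020]{Primary 46L10; 46L37. Secondary 20E05; 20P05; 22D25}
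\keywords{Free group factors; ${\rm W^*}$-superrigidity; Tempered representations; Random subgroups; Strong solidity}

\maketitle

\section{Introduction}

After proving that the free group factors are strongly solid, Ozawa and Popa \cite{OP} asked whether strong solidity and the complete metric approximation property characterize the interpolated free group factors. Houdayer \cite{Ho} showed that they do not. His examples are amalgamated free products of amenable groups, and Jung's entropy obstruction \cite{Ju} separates their factors from $L(\F_n)$. Behind the question lies an older one: how much of the free group can be read in its von Neumann algebra?

Recent work shows that the factor alone retains very little. All the $L(\F_n)$, $2 \leq n \leq \infty$, are isomorphic and have full fundamental group \cite{OAI}. Surface groups \cite{Sh1}, and all non-abelian limit groups \cite{GW}, give the same factor. The flexibility extends to some subalgebras. By \cite{OAI}, the standard inclusions $L(\F_k) \subset L(\F_n)$, $2 \leq k \leq n - 2$, are all isomorphic. Every maximal cyclic subgroup of $\F_n$ generates a freely complemented subalgebra \cite{Sh2, GW}.

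We prove that the opposite happens for a typical subgroup $H < \F_n$ of rank larger than $n$. The position of $L(H)$ inside $L(\F_n)$ then determines the canonical unitaries of $\F_n$, up to scalars and conjugation. The subgroups to which our argument applies are the following.

\begin{assumption}
Let $2 \leq n < \infty$. Let $H < \F_n$ be a finitely generated non-abelian subgroup which is {\it malnormal}: $gHg^{-1} \cap H = \{e\}$ for $g \notin H$. We require that the map
\begin{equation*}
H^1(\F_n, \ell^2(\F_n)) \longrightarrow H^1(H, \ell^2(\F_n) \ominus \ell^2(H)),
\end{equation*}
given by restricting a cocycle to $H$ and projecting its values, be injective with closed range. Both groups act by left translations. As they are non-amenable, both cohomology groups are Hilbert spaces.
\end{assumption}

We write $(u_g)$ for the canonical unitaries of $L(\F_n)$ and $(v_h)$ for those of a second group algebra $L(\Lambda)$. Here is our main theorem.

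\begin{theoremA}
Let $H < \F_n$ satisfy Assumption A. Let $\Lambda$ be any countable torsion-free group, $\Sigma < \Lambda$ any subgroup and $t > 0$. Suppose that $\theta : L(\F_n)^t \to L(\Lambda)$ is a $\ast$-isomorphism with $\theta(L(H)^t) = L(\Sigma)$. Then $t = 1$, and there are an isomorphism $\delta : \F_n \to \Lambda$ with $\delta(H) = \Sigma$, a character $\chi : \F_n \to \T$ and a unitary $w \in L(\Sigma)$ such that
\begin{equation*}
\theta(u_g) = \chi(g) \, w v_{\delta(g)} w^*, \quad \forall g \in \F_n.
\end{equation*}
\end{theoremA}

If $H$ has rank $k < n$, the restriction map has a kernel of von Neumann dimension at least $n - k$, and Assumption A fails. As soon as $k > n$, it holds generically.

\begin{theoremB}
Let $k > n \geq 2$, and let $w_1, \dots, w_k \in \F_n$ be independent uniformly distributed reduced words of length $l$. With probability tending to $1$ as $l \to \infty$, they freely generate a subgroup which satisfies Assumption A.
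\end{theoremB}

For instance, Theorem A applies to the subfactor of $L(\F_2)$ generated by three long random words. The usual invariants of a subfactor give no sign of this rigidity. Both algebras are isomorphic to $L(\F_2)$. By malnormality, $\ell^2(\F_n) \ominus \ell^2(H)$ is an infinite multiple of the coarse $L(H)$-bimodule, exactly as it is for a free factor of $\F_n$.

Theorem A has the following consequences for any $H < \F_n$ satisfying Assumption A.
\begin{enumerate}
\item The ranks of $H$ and of $\F_n$ are invariants of $L(H) \subset L(\F_n)$.
\item The inclusions $L(H)^t \subset L(\F_n)^t$, $t > 0$, are pairwise non-isomorphic, although all the algebras involved are isomorphic to $L(\F_2)$.
\item The automorphisms of $L(\F_n)$ preserving $L(H)$, modulo those implemented by unitaries of $L(H)$, form the group $\T^n \rtimes (\Aut(\F_n, H)/\Ad H)$.
\item The inclusion $C^*_r(H) \subset C^*_r(\F_n)$ determines $H < \F_n$ among {\it all} pairs of countable groups. Indeed, $C^*_r(\F_n)$ has no non-trivial projection \cite{PiV}, which excludes torsion, and a unique trace \cite{Pow}, so that isomorphisms extend to the weak closures.
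\end{enumerate}

The first ${\rm W^*}$-superrigid groups were found by Ioana, Popa and Vaes \cite{IPV}. We use their comultiplication method and their height criterion, in the form given in \cite{KV}. In \cite{IPV} and in later work such as \cite{CI, CIOS}, rigidity originates in property (T) or in commuting non-amenable subalgebras. Neither exists inside a free group factor. We use instead the vanishing of first cohomology with coefficients in {\it tempered} representations. See \cite{Pe, KW} for related notions of rigidity defined through derivations.

The proof of Theorem A has three parts. First, we encode the inclusion in the amalgamated free product
\begin{equation*}
\Gamma_m = \F_n \ast_H \cdots \ast_H \F_n \qquad (m \text{ copies}),
\end{equation*}
and show that $\Gamma_m$ has no tempered first cohomology when $m$ is large. Second, we consider the embeddings $u_g \mapsto \rho(g) \otimes u_g$, where $\rho$ is a finite dimensional unitary representation of $\F_n$. Every such $\rho$ can be joined to the trivial representation by a path. A local rigidity argument along the path shows that the embedding has the same form in the unknown group basis (Theorem \ref{step}). Third, we let $\rho$ approach the regular representation and use bi-exactness to pass to the limit.

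The groups $\Gamma_m$ also lead back to the setting of \cite{Ho}. They give strongly solid factors which can be told apart from the free group factor, and from each other, without free entropy.

\begin{theoremC}
Let $H < \F_n$ satisfy Assumption A and have finite index image in $\Z^n$, as the random subgroups of Theorem B do with probability tending to $1$. For $m$ large, $L(\Gamma_m)$ is strongly solid, has the Haagerup property and the complete metric approximation property, and is not stably isomorphic to a free group factor. Two factors of this kind with different values of $n$ are never stably isomorphic.
\end{theoremC}

Two cases are not treated here. We do not know whether Theorem A holds when $\Lambda$ has torsion; torsion-freeness is used only in Claim \ref{adjoint}. We also prove nothing about random subgroups of rank $2 \leq k \leq n$.

Section \ref{preliminaries} collects the background. Section \ref{keyresult} contains the local rigidity argument. Theorems A, B and C are proved in Sections \ref{result}, \ref{random} and \ref{solid}.

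\section{Preliminaries}\label{preliminaries}

\subsection{Amplifications and heights}

Embeddings of ${\rm II_1}$ factors are unital and normal, and $\sim$ denotes unitary conjugacy. An embedding $A \to B$ has an amplification $A^t \to B^t$, well defined up to $\sim$. Amplification is compatible with composition and with the identification $(A \ovt C)^t = A^t \ovt C$. An inclusion $A \subset B$ is amplified by cutting $\Mat_r(\C) \otimes A \subset \Mat_r(\C) \otimes B$ by a projection $p \in \Mat_r(\C) \otimes A$ with $(\Tr \otimes \tau)(p) = t$. We fix a free ultrafilter $\omega$ on the integers.

\begin{theo}[Ioana, Popa \& Vaes, \cite{IPV}; Krogager \& Vaes, \cite{KV}]\label{height}
Let $G$ and $G'$ be ICC groups, with canonical unitaries $(u_g)$ and $(v_h)$. Assume that $L(G') = pL(G)p$ for a projection $p \in L(G)$, and that
\begin{equation*}
\inf_{h \in G'} \max_{g \in G} |\tau(v_h u_g^*)| > 0.
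\end{equation*}
Then $p = 1$ and $w \T G' w^* = \T G$ for some unitary $w \in L(G)$.
\end{theo}

For $p = 1$ this is Theorem 3.1 of \cite{IPV}. The general statement is a special case of Theorem 4.1 of \cite{KV}.

\subsection{Tempered representations of hyperbolic groups}

A unitary representation is {\it tempered} if it is weakly contained in the regular representation $\lambda$. This property passes to subrepresentations, direct sums, ultrapowers, and tensor products with arbitrary unitary representations. A tempered representation of a non-amenable group has no non-zero invariant vector. We call a positive definite function tempered if its GNS representation is.

Let $\Gamma$ be a torsion-free non-elementary hyperbolic group. The centralizers of its non-trivial elements are cyclic. Hence $\Gamma$ is ICC and its conjugation representation on $\ell^2(\Gamma \setminus \{e\})$ is tempered. We shall use three more facts.
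\begin{itemize}
\item $\Gamma$ has {\it rapid decay} \cite{dlH, Jo}: there is a polynomial $P$ such that $\|\lambda(f)\| \leq P(r) \|f\|_2$ for $f$ supported in the ball $B_r$.
\item $\Gamma$ is {\it bi-exact} \cite[Chapters 5 and 15]{BO}: there is a map $\mu : \Gamma \to \operatorname{Prob}(\Gamma)$ such that
\begin{equation}\label{biexact}
\lim_{x \to \infty} \|\mu(gxh) - g \cdot \mu(x)\|_1 = 0, \quad \forall g, h \in \Gamma.
\end{equation}
\item $L(\Gamma)$ and its amplifications are {\it solid} \cite{Oz}: diffuse subalgebras have amenable relative commutant.
\end{itemize}

\begin{lem}\label{domination}
Let $\varphi, \psi$ be positive definite functions on $\Gamma$ with $|\varphi| \leq \psi$. If $\psi$ is tempered, so is $\varphi$.
\end{lem}

\begin{proof}
We view both functions as functionals on $\C\Gamma$ and may assume $\varphi(e) = 1$. For $f = \psi 1_{B_r}$ we have $\|f\|_2^2 = \psi(f) \leq \psi(e) P(r) \|f\|_2$. Thus $\|\varphi 1_{B_r}\|_2 \leq \psi(e) P(r)$, and $|\varphi(f)| \leq \psi(e) P(r) \|\lambda(f)\|$ for every $f$ supported in $B_r$. For such $f$, Jensen's inequality gives
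\begin{equation*}
|\varphi(f)|^2 \leq \varphi((f^* f)^j)^{1/j} \leq (\psi(e) P(2jr))^{1/j} \|\lambda(f)\|^2.
\end{equation*}
Letting $j \to \infty$, we see that $\varphi$ extends to a state on $C^*_r(\Gamma)$.
\end{proof}

\subsection{Trace inequalities}

The first inequality below is of Kato type. The second is the monotonicity theorem of Lieb and Uhlmann, for which we recall the proof from \cite{Petz}.

\begin{lem}\label{kato}
Let $(B, \tau)$ be a tracial von Neumann algebra, and let $E : B \to A$ be the trace preserving conditional expectation onto a subalgebra.
\begin{enumerate}
\item For $\xi \in B$ and $u, v \in \cU(B)$,
\begin{equation*}
2|\tau(\xi^* u \xi v^*)| \leq \tau(u |\xi^*| u^* |\xi^*|) + \tau(v |\xi| v^* |\xi|).
\end{equation*}
\item Let $\eta \in B_+$ and $\zeta = E(\eta^2)^{1/2}$. Then $\tau(u \eta u^* \eta) \leq \tau(u \zeta u^* \zeta)$ for $u \in \cU(A)$.
\item If moreover $A \subset B$ are ${\rm II_1}$ factors with $[B : A] \leq d^2$, then $\tau(\zeta) \leq d \, \tau(\eta)$.
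\end{enumerate}
\end{lem}

\begin{proof}
$(1)$ Write $\xi = |\xi^*|^{1/2} w |\xi|^{1/2}$, where $w$ is the polar part of $\xi$. Then $\tau(\xi^* u \xi v^*) = \tau(w^* a w b)$, with $a = |\xi^*|^{1/2} u |\xi^*|^{1/2}$ and $b = |\xi|^{1/2} v^* |\xi|^{1/2}$. The right-hand side of the inequality is $\|a\|_2^2 + \|b\|_2^2$.

$(2)$ It suffices to show that $\tau(a^{1/2} b^{1/2}) \leq \tau(E(a)^{1/2} E(b)^{1/2})$ for invertible $a, b \in B_+$. Define an isometry $V : L^2(A) \to L^2(B)$ by $V(x E(b)^{1/2}) = x b^{1/2}$. The positive operators $D\xi = a \xi b^{-1}$ and $D_0 \xi = E(a) \xi E(b)^{-1}$ satisfy $V^* D V = D_0$. By operator concavity, $V^* D^{1/2} V \leq D_0^{1/2}$. Now evaluate at the vector $E(b)^{1/2}$.

$(3)$ For $\varepsilon > 0$, put $a = \eta (\zeta + \varepsilon)^{-1}$. Then $E(a^* a) \leq 1$, so $\|a\| \leq d$ by the Pimsner--Popa inequality \cite{PP}. Hence $\tau(\zeta^2 (\zeta + \varepsilon)^{-1}) = \tau(\eta a) \leq d \, \tau(\eta)$. Let $\varepsilon \to 0$.
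\end{proof}

\section{An intermediate step}\label{keyresult}

In this section, $\Gamma$ is a torsion-free non-elementary hyperbolic group such that
\begin{equation}\label{vanishing}
H^1(\Gamma, \pi) = 0 \quad \text{for every tempered representation } \pi.
\end{equation}
We fix a finite generating set $S$ of $\Gamma$.

\subsection{Local rigidity}

As in Weil's theorem \cite{We}, vanishing cohomology yields local rigidity. We begin with a statement about Hilbert spaces.

\begin{lem}\label{linear}
Let $(\pi_j, \cH_j)$ be unitary representations of $\Gamma$. Let $P_j$ be projections of rank $d$ on $\cH_j$ such that $\|[\pi_j(g), P_j]\| \to 0$ for all $g \in \Gamma$. Assume that the ultraproduct representation $\pi = (\pi_j)_\omega$ is tempered on the kernel of $P = (P_j)_\omega$. Then some $\pi_j$ has an invariant subspace of dimension $d$.
\end{lem}

\begin{proof}
For a projection $Q$ of rank $d$ on $\cH_j$, put
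\begin{equation*}
e_j(Q) = \max_{s \in S} \|\pi_j(s) Q \pi_j(s)^* - Q\|.
\end{equation*}
Suppose that no $e_j$ ever vanishes, and set $C_j = e_j(P_j)^{-1/2} \to \infty$. Say that $Q'$ {\it improves} $Q$ if $\|Q' - Q\| \leq C_j e_j(Q)$ and $e_j(Q') \leq e_j(Q)/2$. An infinite chain of improvements would converge to an invariant projection of rank $d$. So, starting from $P_j$, we reach a projection $Q_j$ which cannot be improved. It satisfies $\|Q_j - P_j\| \leq 2 C_j e_j(P_j) \to 0$.

Put $\varepsilon_j = e_j(Q_j) \to 0$ and
\begin{equation*}
c_j(g) = \varepsilon_j^{-1} (\pi_j(g) Q_j \pi_j(g)^* - Q_j).
\end{equation*}
These operators are selfadjoint and $\|c_j(g)\| \leq |g|$. Hence $c(g) = (c_j(g))_\omega$ is a cocycle for $\Ad \pi$. Since $Q_j + \varepsilon_j c_j(g)$ is a projection, $P c(g) + c(g) P = c(g)$. Thus $c(g) = b(g) + b(g)^*$, where $b(g) = (1 - P) c(g) P$.

The cocycle $b$ takes values in $\Hom(\ran P, \ker P) = \ker P \otimes \overline{\ran P}$, which is a tempered representation. By $(\ref{vanishing})$, $b(g) = T - \pi(g) T \pi(g)^*$ for some $T$ in this space. Write $T = (T_j)_\omega$ with $T_j = (1 - Q_j) T_j Q_j$ bounded, and conjugate $Q_j$ by $\exp(\varepsilon_j (T_j - T_j^*))$. We obtain a projection
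\begin{equation*}
Q_j' = Q_j + \varepsilon_j (T_j + T_j^*) + O(\varepsilon_j^2)
\end{equation*}
with $\lim_\omega e_j(Q_j')/\varepsilon_j = 0$. So $Q_j'$ improves $Q_j$ for $\omega$-almost every $j$, a contradiction.
\end{proof}

We now apply this to perturbations which are small only in $\|\cdot\|_2$. Such a perturbation may be large on a projection of small trace. Lemma \ref{kato} is what controls the vectors concentrated there.

\begin{prop}\label{local}
Let $\cM$ be a ${\rm II_1}$ factor, and let $x : \Gamma \to \cU(\cM)$ be a homomorphism such that $\Ad x$ is tempered on $L^2(\cM) \ominus \C$. Let $\iota_j : \cM \to \Mat_d(\C) \otimes \cM$ be embeddings whose ranges have index $d^2$, and let $\rho_j : \Gamma \to \cU(d)$ be homomorphisms. Assume that
\begin{equation*}
\lim_j \|\iota_j(x_g) - \rho_j(g) \otimes x_g\|_2 = 0, \quad \forall g \in \Gamma.
\end{equation*}
Then, for some $j$ and some homomorphism $\rho' : \Gamma \to \cU(d)$, the homomorphisms $\iota_j \circ x$ and $\rho' \otimes x$ are unitarily conjugate.
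\end{prop}

\begin{proof}
Let $\cH = \C^d \otimes L^2(\cM)$, viewed as the first column of $L^2(\Mat_d(\C) \otimes \cM)$. Define $\pi_j(g) \xi = \iota_j(x_g) \xi (1 \otimes x_g)^*$. The projection onto $\C^d \otimes 1$ asymptotically commutes with $\pi_j(g)$. We check the temperedness hypothesis of Lemma \ref{linear}.

Let $\cH_b \subset \cH^\omega$ be the closure of the space of sequences which are bounded in operator norm. It is invariant under $\pi = (\pi_j)_\omega$ and contains $\C^d \otimes 1$. On $\cH_b$, the representation $\pi$ agrees with $(\lim_\omega \rho_j) \otimes (\Ad x)^\omega$. It is therefore tempered on $\cH_b \ominus (\C^d \otimes 1)$.

Let $\xi = (\xi_j)_\omega$ be orthogonal to $\cH_b$. We may take $\xi_j \in \C^d \otimes \cM$. Pairing $\xi$ with the sequence of polar parts of the $\xi_j$ gives
\begin{equation*}
\lim_\omega \tau(|\xi_j|) = \lim_\omega \tau(|\xi_j^*|) = 0.
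\end{equation*}
Define $\zeta_j, \zeta_j' \in \cM_+$ by
\begin{equation*}
\iota_j(\zeta_j) = E_{\iota_j(\cM)}(\xi_j \xi_j^*)^{1/2}, \qquad 1 \otimes \zeta_j' = E_{1 \otimes \cM}(\xi_j^* \xi_j)^{1/2}.
\end{equation*}
Both sequences are bounded in $\|\cdot\|_2$. By Lemma \ref{kato}(3), their traces tend to $0$ along $\omega$. So they define vectors $\zeta, \zeta'$ in the ultrapower of $L^2(\cM) \ominus \C$. Parts (1) and (2) of the same lemma give
\begin{equation*}
2 |\langle \pi(g) \xi, \xi \rangle| \leq \langle (\Ad x_g) \zeta, \zeta \rangle + \langle (\Ad x_g) \zeta', \zeta' \rangle.
\end{equation*}
The right-hand side is a tempered positive definite function. By Lemma \ref{domination}, $\pi$ is tempered on $\cH_b^\perp$.

By Lemma \ref{linear}, some $\pi_j$ has an invariant subspace of dimension $d$. Use an orthonormal basis of it, suitably scaled, as the columns of $W \in L^2(\Mat_d(\C) \otimes \cM)$. Then $(\Id \otimes \tau)(W^* W) = 1$ and
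\begin{equation*}
\iota_j(x_g) W = W (\rho'(g) \otimes x_g), \quad \forall g \in \Gamma,
\end{equation*}
for some $\rho' : \Gamma \to \cU(d)$. The vector $|W|$ is invariant under $\Ad(\rho' \otimes x)$, and this representation is tempered on the orthogonal complement of $\Mat_d(\C) \otimes 1$. Hence $|W| \in \Mat_d(\C) \otimes 1$, so $|W| = 1$ and $W$ is unitary.
\end{proof}

\subsection{The key result}

Write $M = L(\Gamma)$ and $\cP = \Mat_r(\C) \otimes M$. Let $p \in \cP$ be a projection with $(\Tr \otimes \tau)(p) = t > 0$. Suppose that $N = p \cP p$ is the von Neumann algebra of a countable group $G$, with canonical unitaries $(v_h)$. Homomorphisms $\rho : \Gamma \to \cU(d)$ and $\sigma : G \to \cU(d)$ define embeddings
\begin{align*}
\alpha_\rho &: \cP \to \Mat_d(\C) \otimes \cP, & \alpha_\rho(a \otimes u_g) &= \rho(g) \otimes a \otimes u_g, \\
\beta_\sigma &: N \to \Mat_d(\C) \otimes N, & \beta_\sigma(v_h) &= \sigma(h) \otimes v_h.
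\end{align*}
We also write $\alpha_\rho$ for the corresponding embedding of $M$. Its range has index $d^2$ in $\Mat_d(\C) \otimes M$, because an orthonormal basis of $\Mat_d(\C) \otimes 1$ is an orthonormal basis over $\alpha_\rho(M)$.

\begin{theo}\label{step}
Assume that $G$ is torsion-free, and that $\rho$ can be joined to the trivial representation by a path in $\Hom(\Gamma, \cU(d))$. Then there are a homomorphism $\sigma : G \to \cU(d)$ and $W \in \Mat_d(\C) \otimes \cP$ such that $W^* W = 1 \otimes p$, $W W^* = \alpha_\rho(p)$ and
\begin{equation*}
\alpha_\rho(y) W = W \beta_\sigma(y), \quad \forall y \in N.
\end{equation*}
\end{theo}

\begin{proof}
Let $\gamma_\rho : N \to \Mat_d(\C) \otimes N$ be the amplification by $t$ of $\alpha_\rho : M \to \Mat_d(\C) \otimes M$. We have to find $\sigma$ with $\gamma_\rho \sim \beta_\sigma$.

Let $\Delta : N \to N \ovt N$ be the comultiplication, $\Delta(v_h) = v_h \otimes v_h$. Amplifying it by $1/t$ gives an embedding $\Delta' : M \to \cM$, where $\cM = M \ovt N$. Put $x_g = \Delta'(u_g)$.

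\begin{claim}\label{adjoint}
$\Ad x$ is tempered on $L^2(\cM) \ominus \C$.
\end{claim}

\begin{proof}[Proof of Claim $\ref{adjoint}$]
As a $\Delta(N)$-bimodule, $L^2(N \ovt N) \ominus L^2(\Delta(N))$ is the direct sum of the bimodules generated by the vectors $v_h \otimes 1$, where $h$ runs over representatives of the non-trivial conjugacy classes of $G$. The summand of $h$ is isomorphic to $L^2\langle N, e_{L(C_G(h))} \rangle$. As $h$ has infinite order and $N$ is solid, $L(C_G(h))$ is amenable. So the direct sum is weakly contained in the coarse $N$-bimodule.

By amplification, $L^2(\cM) \ominus L^2(\Delta'(M))$ is weakly contained in the coarse $M$-bimodule. Conjugation by $\Gamma$ on the coarse bimodule is a multiple of $\lambda$, so $\Ad x$ is tempered on this subspace. On $L^2(\Delta'(M)) \ominus \C$, it is the conjugation representation on $\ell^2(\Gamma \setminus \{e\})$, which is tempered as well.
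\end{proof}

\begin{claim}\label{path}
There is $\rho' : \Gamma \to \cU(d)$ such that $(\gamma_\rho \otimes \Id) \Delta \sim (\Id \otimes \Delta) \gamma_{\rho'}$.
\end{claim}

\begin{proof}[Proof of Claim $\ref{path}$]
Let $(\rho_s)_{0 \leq s \leq 1}$ be a path from the trivial representation to $\rho$. Let $I$ be the set of $s$ for which $(\alpha_{\rho_s} \otimes \Id) \circ x$ is unitarily conjugate to $\rho' \otimes x$ for some $\rho'$. Then $0 \in I$.

Suppose that $I \neq [0, 1]$. There are $s_j \in I$ and $s_j' \notin I$ with $|s_j - s_j'| \to 0$. Choose unitaries $W_j$ and representations $\rho_j'$ such that
\begin{equation*}
W_j^* (\alpha_{\rho_{s_j}} \otimes \Id)(x_g) W_j = \rho_j'(g) \otimes x_g,
\end{equation*}
and put $\iota_j = \Ad(W_j^*) \circ (\alpha_{\rho_{s_j'}} \otimes \Id)$. For every $y \in \cM$, the map $s \mapsto (\alpha_{\rho_s} \otimes \Id)(y)$ is uniformly continuous for $\|\cdot\|_2$. Indeed, this is clear for $y \in \C\Gamma \otimes N$, and the embeddings are isometric. Hence $\|\iota_j(x_g) - \rho_j'(g) \otimes x_g\|_2 \to 0$. Proposition \ref{local} shows that some $s_j'$ lies in $I$, which is absurd.

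Thus $1 \in I$, that is, $(\alpha_\rho \otimes \Id) \Delta' \sim (\Id \otimes \Delta') \alpha_{\rho'}$. It remains to amplify by $t$.
\end{proof}

Write $\gamma = \gamma_\rho$. The embedding $(\Id \otimes \Delta) \gamma_{\rho'}$ is unchanged by the flip of the last two legs of $\Mat_d(\C) \otimes N \ovt N$. By Claim \ref{path}, there is therefore a unitary $U$ in this algebra with
\begin{equation}\label{flip}
\gamma(v_h)_{12} (v_h)_3 \, U = U \, \gamma(v_h)_{13} (v_h)_2, \quad \forall h \in G.
\end{equation}
Let $G$ act on $\cK = \C^d \otimes L^2(N)$ by $\kappa(h) \xi = \gamma(v_h) \xi v_h^*$. The map $\xi \otimes \bar{\eta} \mapsto \xi_{12} \eta_{13}^*$ identifies $\cK \otimes \bar{\cK}$ with $L^2(\Mat_d(\C) \otimes N \ovt N)$, up to a scalar. Equation $(\ref{flip})$ says that $U$ is invariant under $\kappa \otimes \bar{\kappa}$. Hence $U \in \cK_0 \otimes \bar{\cK}$, where $\cK_0$ is the closed span of the finite dimensional subrepresentations of $\kappa$.

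Consider a subrepresentation $\sigma$ of $\kappa$ of finite dimension $d'$. An orthonormal basis of it gives $V \in \Mat_{d, d'}(\C) \otimes L^2(N)$ with $(\Id \otimes \tau)(V^* V) = 1$ and
\begin{equation*}
\gamma(v_h) V = V (\sigma(h) \otimes v_h), \quad \forall h \in G.
\end{equation*}
Since $N$ is a factor, $G$ is ICC, and its conjugation representation on $\ell^2(G \setminus \{e\})$ has no non-zero finite dimensional subrepresentation. It follows that $|V| \in \Mat_{d'}(\C) \otimes 1$. So $V^* V = 1$, and in particular $d' \leq d$.

Thus $\cK_0$ is itself finite dimensional, and we may take for $V$ the isometry associated with $\cK_0$. Then $(V V^*)_{12} U = U$, so $V V^* = 1$. We conclude that $d' = d$ and $\gamma = \Ad(V) \circ \beta_\sigma$.
\end{proof}

\section{$L(H) \subset L(\F_n)$ is superrigid under Assumption A}\label{result}

\subsection{Properties of the group $\Gamma_m$}

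Let $H < \F_n$ satisfy Assumption A. Let $\Gamma_m = F_1 \ast_H \cdots \ast_H F_m$, where the $F_i$ are copies of $\F_n$. We identify $\F_n$ with $F_1$. Identifying all the copies gives a retraction $\Gamma_m \to \F_n$.

\begin{prop}\label{properties}
The group $\Gamma_m$ is torsion-free, non-elementary and hyperbolic. For $m$ large enough, it satisfies $(\ref{vanishing})$.
\end{prop}

\begin{proof}
An amalgam of torsion-free groups is torsion-free. An amalgam of two hyperbolic groups over a subgroup which is quasiconvex in both and malnormal in one is hyperbolic \cite{BF, KM}. The retraction shows that $H$ is undistorted in each $\Gamma_m$. So $\Gamma_m$ is hyperbolic, by induction on $m$.

Write $\Gamma = \Gamma_m$. Let $S$ be the union of the standard bases of the $F_i$, and fix a free basis $S_H$ of $H$. We norm cocycles of $F_i$ and of $H$ by their values on these bases. Given a unitary representation $(\pi, \cH)$ of $\Gamma$, an element $b \in \cH^S$ is the same as a tuple of cocycles $b_i \in Z^1(F_i, \pi)$. Define
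\begin{equation*}
\partial \xi = (\xi - \pi(s) \xi)_{s \in S}, \qquad D b = (b_i(w) - b_1(w))_{i \leq m, \, w \in S_H}.
\end{equation*}
Both operators are given by matrices over $\C\Gamma$, and $H^1(\Gamma, \pi) = \ker D / \ran \partial$. We first take $\pi = \lambda$ and show that, for $m$ large,
\begin{equation}\label{gap}
\operatorname{dist}(b, \ran \partial) = O(\|Db\|).
\end{equation}

Let $\Omega_i \subset \Gamma$ be the set of elements whose reduced form begins with a letter of $F_i \setminus H$. These sets are disjoint and invariant under left multiplication by $H$. They define pairwise orthogonal projections $R_i$ on $H^1(H, \ell^2(\Gamma))$. Every coset $F_i y$ has a representative $y \notin \Omega_i$, and then $F_i y \cap \Omega_i = (F_i \setminus H) y$. We can thus apply Assumption A on each coset. Writing $\eta_i \in H^1(H, \ell^2(\Gamma))$ for the class of $b_i|_H$, we get
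\begin{equation}\label{restriction}
\|\eta_i\| \leq K \|[b_i]\|, \qquad \|[b_i]\| \leq K \|R_i \eta_i\|,
\end{equation}
with a constant $K$ independent of $m$. We have $\|\eta_i - \eta_1\| \leq \|Db\|$ for all $i$, and $\|R_i \eta_1\| \leq m^{-1/2} \|\eta_1\|$ for at least one $i$. Therefore
\begin{equation*}
\|\eta_1\| \leq K^2 m^{-1/2} \|\eta_1\| + (K^2 + 1) \|Db\|.
\end{equation*}
If $m > K^4$, all the $\eta_i$ are $O(\|Db\|)$. By $(\ref{restriction})$, each $b_i$ lies within $O(\|Db\|)$ of the coboundary of a vector $\xi_i$. Comparing values on $S_H$, we find that $\xi_i - \xi_1$ is moved by $O(\|Db\|)$ under each element of $S_H$. Since $H$ is non-amenable, $\|\xi_i - \xi_1\| = O(\|Db\|)$. This proves $(\ref{gap})$.

By $(\ref{gap})$ and the non-amenability of $\Gamma$, the operator $D^* D + \partial \partial^*$ is invertible in the regular representation. It is then invertible in every tempered representation $\pi$. Given $b \in \ker D$, write $b = D^* D b' + \partial \partial^* b'$. The first term lies in $\ker D \cap \ran D^* = 0$, so $b \in \ran \partial$.
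\end{proof}

\subsection{Intertwiners in the ultraproduct}

The next lemma prevents the intertwiners of Theorem \ref{step} from escaping to infinity as $d$ grows. Its proof is a boundary argument of the kind used in \cite{Oz, BIP}.

\begin{lem}\label{tight}
Let $\Gamma$ be a non-elementary hyperbolic group and $M = L(\Gamma)$. Let $Q_j$ be tracial von Neumann algebras and $Q = \prod_\omega Q_j$. Let $Z \in \prod_\omega (Q_j \ovt M)$. Assume that for every $g \in \Gamma$ there are $c_g \in \cU(Q)$ and a contraction $y_g \in Q \ovt M$ with
\begin{equation*}
(c_g \otimes u_g) Z = Z y_g.
\end{equation*}
Then $Z \in Q \ovt M$.
\end{lem}

\begin{proof}
After subtracting $E_{Q \ovt M}(Z)$, we may assume that $Z \perp Q \ovt M$, and we must show that $Z = 0$. Represent $Z$ by a bounded sequence $Z_j = \sum_{x \in \Gamma} Z_j(x) \otimes u_x$. Then $\lim_\omega \|Z_j(x)\|_2 = 0$ for every $x$. Let $\ell^\infty(\Gamma)$ act on $L^2(Q_j \ovt M)$ by multiplication of Fourier coefficients. The positive functional $\Phi(f) = \lim_\omega \langle f \cdot Z_j, Z_j \rangle$ vanishes on $c_0(\Gamma)$.

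Let $f \in \ell^\infty(\Gamma)$ satisfy $f(\cdot \, h) - f \in c_0(\Gamma)$ for all $h \in \Gamma$. For $y = (y_j)_\omega$ in the algebraic tensor product $Q \otimes \C\Gamma$, lifted coefficient by coefficient, we have $\lim_\omega \|f \cdot (Z_j y_j) - (f \cdot Z_j) y_j\|_2 = 0$. Hence
\begin{equation*}
\lim_\omega \langle f \cdot (Z_j y_j), Z_j y_j \rangle = \lim_\omega \langle f \cdot Z_j, Z_j y_j y_j^* \rangle.
\end{equation*}
Both sides are $\|\cdot\|_2$-continuous in $y$ on bounded sets. By Kaplansky's theorem, the identity holds for $y = y_g$. Since $y_g$ is a contraction and $\|Z y_g\|_2 = \|Z\|_2$, we have $Z y_g y_g^* = Z$. The identity thus reads $\Phi(f(g \, \cdot)) = \Phi(f)$.

For $\varphi \in \ell^\infty(\Gamma)$, apply this to $f_\varphi(x) = \langle \varphi, \mu(x) \rangle$, with $\mu$ as in $(\ref{biexact})$. It follows that $\varphi \mapsto \Phi(f_\varphi)$ is a left invariant positive functional on $\ell^\infty(\Gamma)$ of norm $\|Z\|_2^2$. As $\Gamma$ is non-amenable, $Z = 0$.
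\end{proof}

\subsection{Proof of Theorem A}

Take $m$ as in Proposition \ref{properties}, and write $\Gamma = \Gamma_m$, $M = L(\Gamma)$ and $\cP = \Mat_r(\C) \otimes M$, with $r \geq t$. Let $e = e_{11} \otimes 1$. Choose a projection $p \in \Mat_r(\C) \otimes L(H)$ of trace $t$, with $p \leq e$ if $t \leq 1$ and $p \geq e$ if $t > 1$. Through $\theta$, we identify
\begin{equation*}
L(\Sigma) = p (\Mat_r(\C) \otimes L(H)) p, \qquad L(\Lambda) = p (\Mat_r(\C) \otimes L(\F_n)) p.
\end{equation*}
Since $L(H)$ is a factor, $N = p \cP p$ is the free product of $m$ copies of $L(\Lambda)$ amalgamated over $L(\Sigma)$. So $N = L(G)$, where $G = \Lambda \ast_\Sigma \cdots \ast_\Sigma \Lambda$ is torsion-free. We view $\Lambda$ as the first copy.

As $\F_n$ is residually finite, it has representations $\rho_j : \F_n \to \cU(d_j)$ whose normalized characters converge to $\delta_e$. Each $\rho_j$ can be joined to the trivial representation, because $\Hom(\F_n, \cU(d)) = \cU(d)^n$ is path connected. Extend $\rho_j$ to $\Gamma$ through the retraction. Theorem \ref{step} provides $\sigma_j$ and $W_j$.

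Put $Q = \prod_\omega \Mat_{d_j}(\C)$, and denote by $\rho$, $\sigma$, $\alpha$, $\beta$, $W$ the ultraproducts of $\rho_j$, $\sigma_j$, $\alpha_{\rho_j}$, $\beta_{\sigma_j}$, $W_j$. The maps $\alpha$ and $\beta$ take values in $Q \ovt \cP$, as one checks on group elements. The unitaries $\rho(g)$, $g \in \F_n$, are orthonormal in $L^2(Q)$, and
\begin{equation}\label{limit}
\alpha(y) = W \beta(y) W^*, \qquad \beta(y) = W^* \alpha(y) W, \qquad \forall y \in N.
\end{equation}

\begin{claim}\label{inside}
$W \in Q \ovt \cP$.
\end{claim}

\begin{proof}[Proof of Claim $\ref{inside}$]
Choose partial isometries $a_1 = p, a_2, \dots, a_\nu \in \cP p$ with $\sum_i a_i a_i^* = 1$. Let $Z$ be the $\nu \times \nu$ matrix whose first row is $(\alpha(a_i) W)_i$ and whose other rows vanish. For $g \in \Gamma$, we have
\begin{equation*}
\alpha(u_g) \alpha(a_i) W = \sum_{i'} \alpha(a_{i'}) W \beta(a_{i'}^* u_g a_i),
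\end{equation*}
and the matrix $(\beta(a_{i'}^* u_g a_i))_{i', i}$ is a contraction. Apply Lemma \ref{tight} with $Q_j = \Mat_\nu(\C) \otimes \Mat_{d_j}(\C) \otimes \Mat_r(\C)$. The first entry of $Z$ is $W$.
\end{proof}

Claim \ref{inside} and Kaplansky's theorem have the following consequence. For every $\varepsilon > 0$ there is $J$ such that, for all contractions $a \in Q$ and $b \in \cP$, the elements $W (a \otimes b) W^*$ and $W^* (a \otimes b) W$ lie within $\varepsilon$ in $\|\cdot\|_2$ of a sum of $J$ elementary tensors. On the other hand, let $z = \sum_i z_i \, \xi_i \otimes \eta_i$, where $z_i \in \C$ and $(\xi_i)$, $(\eta_i)$ are orthonormal families. The $|z_i|$ are the singular values of $z$. So if $z$ lies within $\|z\|_2/2$ of a sum of $J$ elementary tensors, then
\begin{equation}\label{schmidt}
\max_i |z_i|^2 \geq \frac{3}{4J} \|z\|_2^2.
\end{equation}

{\bf First case: assume $t \leq 1$.} Then $L(\Lambda) = p L(\F_n) p$. For $h \in \Lambda$, $(\ref{limit})$ gives
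\begin{equation*}
\sum_{g \in \F_n} \tau(v_h u_g^*) \, \rho(g) \otimes u_g = W (\sigma(h) \otimes v_h) W^*.
\end{equation*}
By $(\ref{schmidt})$, $\max_g |\tau(v_h u_g^*)|$ is bounded below independently of $h$. Theorem \ref{height} shows that $t = 1$ and that $w \T\Lambda w^* = \T\F_n$ for some unitary $w \in L(\F_n)$.

{\bf Second case: assume $t > 1$.} Then $L(\F_n) = e L(\Lambda) e$. We first check that the $\sigma(h)$, $h \in \Lambda$, are orthonormal. For $a, a' \in Q$ and $b, b' \in \cP$, we have
\begin{equation*}
\tau\big( (a \otimes b) \alpha(v_h) (a' \otimes b') (1 \otimes v_h^*) \big) = \tau(b \, \Psi(v_h) \, b' v_h^*),
\end{equation*}
where $\Psi$ is the Fourier multiplier on $\Mat_r(\C) \otimes L(\F_n)$ with symbol $g \mapsto \tau(a \rho(g) a')$. This symbol belongs to $\ell^2(\F_n)$. So $\Psi$ is compact on $L^2$, and the expression tends to $0$ as $h \to \infty$ in $\Lambda$. By Claim \ref{inside}, the trace of $W^* \alpha(v_h) W (1 \otimes v_h^*) = \sigma(h) \otimes p$ tends to $0$ as well. The function $\tau \circ \sigma$ is constant on conjugacy classes and $\Lambda$ is ICC. Hence $\tau(\sigma(h)) = 0$ for every non-trivial $h \in \Lambda$.

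Now expand $u_g = \sum_{h \in \Lambda} z_{g, h} v_h$ for $g \in \F_n$. By $(\ref{limit})$,
\begin{equation*}
\sum_{h \in \Lambda} z_{g, h} \, \sigma(h) \otimes v_h = W^* (\rho(g) \otimes u_g) W.
\end{equation*}
By $(\ref{schmidt})$, $\max_h |z_{g, h}|$ is bounded below independently of $g$. Theorem \ref{height}, with the roles of the groups exchanged, gives $e = p$. So this case does not occur.

We have shown that $t = 1$ and that $u_g = \chi(g) w v_{\delta(g)} w^*$ for an isomorphism $\delta : \F_n \to \Lambda$, a character $\chi$ and a unitary $w \in L(\F_n)$. It remains to locate $w$. Put $H' = \delta^{-1}(\Sigma)$, so that $L(H') = w L(H) w^*$. Then
\begin{equation*}
gH \mapsto \|E_{L(H)}(u_g^* w)\|_2^2
\end{equation*}
is an $H'$-invariant probability measure on $\F_n/H$. Each point of its support is fixed by a finite index subgroup of the infinite group $H'$. By malnormality, no non-trivial element fixes two points. So the support is a single coset $g_0 H$. Thus $w = u_{g_0} w_0$ with $w_0 \in L(H) = L(\Sigma)$, and $H' = g_0 H g_0^{-1}$. Replacing $w$ by $w_0$ and $\delta$ by $\delta \circ \Ad(g_0)$ completes the proof. \qed

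\section{Random subgroups satisfy Assumption A}\label{random}

Fix $k > n \geq 2$ and put $q = 2n - 1$. Constants $C$ depend only on $n$ and $k$.

\subsection{Technical results}

Let $N_i$ be the largest number of occurrences of a single word of length $i$ as a subword of $w_1^{\pm 1}, \dots, w_k^{\pm 1}$. Put $\nu = \lceil 3 \log_q l \rceil$.

\begin{lem}\label{words}
With probability tending to $1$ as $l \to \infty$, the following hold.
\begin{enumerate}
\item $N_\nu = 1$.
\item Every reduced word of length $1 \leq i \leq \frac14 \log_q l$ occurs $l/(2n q^{i - 1}) + O(l^{3/4})$ times in each $w_j$.
\item $N_i \leq C l (q^{-i} + l^{-1/4})$ for all $i \geq 1$.
\end{enumerate}
\end{lem}

\begin{proof}
Given the preceding letters, a letter takes any prescribed value with probability at most $1/q$. Also, a reduced word cannot overlap its inverse. So two distinct positions carry the same subword of length $\nu$ with probability at most $q^{-\nu} \leq l^{-3}$, and $(1)$ follows from a union bound.

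The letters of $w_j$ form a stationary, irreducible, aperiodic Markov chain. The number of occurrences of a word of length $i$ therefore has variance at most $Cil$. It deviates from its mean by more than $l^{3/4}$ with probability at most $C i l^{-1/2}$. There are $O(l^{1/4})$ words to consider in $(2)$, so $(2)$ follows. Finally, $(3)$ follows from $(2)$, because $N_i$ is non-increasing.
\end{proof}

Let $X$ be the Cayley tree of $\F_n$, with edges $[x, xs]$. A cocycle $b \in Z^1(\F_n, \ell^2(\F_n))$ corresponds to a square summable $1$-form $\phi$ on $X$ by the formula
\begin{equation*}
\phi[x, xw] = b(w)(x^{-1}),
\end{equation*}
where $\phi[x, y]$ is the sum of $\phi$ along the geodesic from $x$ to $y$. We have $\|\phi\| = \|b\|$ when each edge is counted once. The orthogonal complement of the coboundaries consists of the {\it harmonic} forms. These are the forms with $\sum_s b(s) = 0$, where $s$ runs over the generators and their inverses.

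The {\it root} of a geodesic segment in $X$ is its vertex closest to the identity. An edge of the segment has {\it depth} $i$ if it is the $i$-th edge met when moving away from the root. At most two edges have a given depth. We shall repeatedly use the following observation.

\begin{quote}
$(\ast)$ A segment in which an edge $\epsilon$ has depth at least $i$ contains the last $i$ edges of the geodesic from the identity through $\epsilon$. Hence the number of such segments of the form $[x, xw]$ is at most the number of occurrences in $w^{\pm 1}$ of one word of length $i$, which depends only on $\epsilon$.
\end{quote}

For a reduced word $u = u'u''$ with $|u'| = |u''| = r$, put
\begin{equation*}
Q_u(\phi) = \sum_y |\phi[y u'^{-1}, y u'']|^2,
\end{equation*}
where $y$ runs over the vertices which are the root of $[y u'^{-1}, y u'']$. Note that $Q_u(\phi) \leq 4r^2 \|\phi\|^2$. Let $Q_r$ be the average of $Q_u$ over all reduced words of length $2r$.

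\begin{lem}\label{average}
For every harmonic form $\phi$,
\begin{equation*}
Q_r(\phi)^{1/2} \geq \big( (n - 1)^{-1/2} - C q^{-r/2} \big) \|\phi\|.
\end{equation*}
\end{lem}

\begin{proof}
Let $w = s_1 \cdots s_l$ be a uniform reduced word. Then $b(w) = \sum_i Y_i$, where $Y_i = \lambda(s_1 \cdots s_{i - 1}) b(s_i)$. We have $\E \|Y_i\|^2 = \|\phi\|^2/n$. By harmonicity,
\begin{equation*}
\E(Y_{i + 1} \mid s_1, \dots, s_i) = -q^{-1} \lambda(s_1 \cdots s_i) b(s_i^{-1}) = q^{-1} Y_i.
\end{equation*}
Therefore
\begin{equation*}
\lim_{l \to \infty} \frac1l \, \E \|b(w)\|^2 = \frac{q + 1}{q - 1} \cdot \frac{\|\phi\|^2}{n} = \frac{\|\phi\|^2}{n - 1}.
\end{equation*}

Split the function $x \mapsto l^{-1/2} \phi[x, xw]$ as $\sum_{i \geq 1} f_i$, where $f_i$ collects the edges of depth $i$. A given word of length $i$ occurs at most $2l q^{-i}$ times in $w^{\pm 1}$ on average. By $(\ast)$, $\E \|f_i\|^2 \leq 4 q^{-i} \|\phi\|^2$.

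To compute $\|f_1 + \cdots + f_r\|^2$, sort the segments $[x, xw]$ by the position of their root. A position at distance at least $r$ from both ends contributes $Q_u(\phi)/l$, where $u$ is the subword of length $2r$ centered there. Each of the $2r$ other positions contributes at most $4r^2 \|\phi\|^2/l$. So $\E \|f_1 + \cdots + f_r\|^2 \to Q_r(\phi)$ as $l \to \infty$. The triangle inequality concludes the proof.
\end{proof}

\subsection{Proof of Theorem B}

Assume that $l$ is large and that the conclusions of Lemma \ref{words} hold. Let $H = \langle w_1, \dots, w_k \rangle$. Since $N_\nu = 1$, the Stallings graph of $H$ consists of a central tree of radius less than $\nu$ and of $k$ arcs of length at least $l - 2\nu$. So the $w_j$ are free generators.

The subgroup $H$ is malnormal, by a standard argument (see \cite{BNW}). Suppose that a non-trivial reduced word labels two loops in the Stallings graph. The first loop runs through a whole arc. Meanwhile, the second runs through $\nu$ consecutive edges of some arc. As $N_\nu = 1$, the two loops coincide there, and hence everywhere.

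Call the segments $[x, x w_j]$, $x \in \F_n$, $j \leq k$, the {\it long segments}. We regard them as the edges of the Cayley trees of the cosets $xH$. Up to the factor $l^{-1/2}$, restriction of cocycles to $H$ is the operator
\begin{equation*}
(T\phi)(x, j) = l^{-1/2} \phi[x, x w_j].
\end{equation*}
Let $\Pi$ be the projection onto the orthogonal complement of the $H$-coboundaries. It acts separately on each coset. Its diagonal coefficients all equal $1 - 1/k$, because the $2k$-regular tree is edge transitive and its coboundaries have von Neumann dimension $1$. Let $R$ be the restriction to the cosets other than $H$. We have to bound $\|R \Pi T \phi\|$ from below for harmonic $\phi$.

We split $T$ as in the proof of Haagerup's inequality \cite{Ha}. Call an edge of a long segment {\it central} if it is not among the first $2\nu$ or the last $2\nu$ edges. Write
\begin{equation*}
T = T_0 + A + T_\infty, \qquad A = T_1 + \cdots + T_\nu.
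\end{equation*}
Here $T_0$ collects the non-central edges, $T_i$ the central edges of depth $i$, and $T_\infty$ the central edges of depth larger than $\nu$. The triangle inequality gives $\|T_0\| \leq 4\nu \sqrt{k/l} = o(1)$. By $(\ast)$ and the Cauchy--Schwarz inequality,
\begin{equation}\label{pieces}
\|T_i\|^2 \leq 2N_i/l \quad (1 \leq i \leq \nu), \qquad \|T_\infty\|^2 \leq N_\nu = 1.
\end{equation}

\begin{claim}\label{onepercoset}
$\|R \Pi A \phi\|^2 = (1 - 1/k) \|A \phi\|^2$.
\end{claim}

\begin{proof}[Proof of Claim $\ref{onepercoset}$]
The long segments of a coset cover a subtree of $X$, which is a copy of the universal cover of the Stallings graph. Suppose that $A\phi$ does not vanish on one of them. Its root is then at distance more than $\nu$ from both ends. So the root has valence two in the subtree and lies on no other long segment of the coset. It is a local minimum of the distance to the identity on the subtree, hence the unique global minimum.

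It follows that $A\phi$ is non-zero on at most one long segment in each coset. It vanishes on the coset $H$, where the minimum is attained at the identity. The claim now follows from the value of the diagonal coefficients of $\Pi$.
\end{proof}

Fix $r$. In what follows, $o(1)$ refers to $l \to \infty$ and is uniform in $\phi$. By $(\ref{pieces})$ and Lemma \ref{words}(3),
\begin{equation*}
\|T_{r + 1} + \cdots + T_\nu\| \leq C q^{-r/2} + C \nu l^{-1/8} = C q^{-r/2} + o(1).
\end{equation*}
In $\|(T_1 + \cdots + T_r) \phi\|^2$, keep only the long segments whose root is at distance at least $2\nu + r$ from both ends. Each such position in each $w_j$ contributes $Q_u(\phi)/l$, where $u$ is the subword of length $2r$ centered there. By Lemma \ref{words}(2),
\begin{equation*}
\|(T_1 + \cdots + T_r) \phi\|^2 \geq k \, Q_r(\phi) - o(1) \|\phi\|^2.
\end{equation*}
Combining these estimates with Lemma \ref{average} and Claim \ref{onepercoset}, we obtain, for every harmonic $\phi$,
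\begin{equation*}
\|R \Pi T \phi\| \geq \left( \sqrt{\frac{k - 1}{n - 1}} - 1 - C q^{-r/2} - o(1) \right) \|\phi\|.
\end{equation*}
Since $k > n$, the constant is positive once $r$, and then $l$, are large enough. \qed

\section{Strongly solid factors which remember the rank}\label{solid}

\subsection{Characters of $\Gamma_m$}

Suppose that $H$ has finite index image in $\Z^n$. Two homomorphisms from $\F_n$ to the reals which agree on $H$ are then equal. So $\Gamma_m$ has first Betti number $n$, and $\Hom(\Gamma_m, \T)$ is the product of $\T^n$ and a finite group.

Random subgroups satisfy this hypothesis. By the central limit theorem for finite Markov chains, the images of the $w_j$ in $\Z^n$, divided by $\sqrt{l}$, converge in law to independent Gaussian vectors. The computation which opens the proof of Lemma \ref{average} shows that their covariance is $(n - 1)^{-1}$ times the identity. Hence the first $n$ images are linearly independent with probability tending to $1$.

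\subsection{Proof of Theorem C}

Take $m$ as in Proposition \ref{properties} and write $\Gamma = \Gamma_m$. Since $\Gamma$ is hyperbolic and ICC, $L(\Gamma)$ is strongly solid \cite{CS}. The group $\Gamma$ has a quasiconvex hierarchy, so it is virtually compact special \cite{Wi}. A finite index subgroup thus acts properly on a finite dimensional ${\rm CAT}(0)$ cube complex. Consequently, $\Gamma$ has the Haagerup property and is weakly amenable with constant $1$ (see \cite{GH}). This gives the two approximation properties of $L(\Gamma)$.

Suppose that $L(\Gamma)^t = L(G)$ with $G$ torsion-free. Apply Theorem \ref{step} with $d = 1$. For each $\chi$ in the identity component $\T^n$ of $\Hom(\Gamma, \T)$, the automorphism defined by $\chi$ agrees, up to an inner automorphism, with the one defined by a character of $G$. Non-trivial characters of an ICC group define outer automorphisms. We therefore get an injective homomorphism
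\begin{equation}\label{torus}
\T^n \hookrightarrow \Hom(G, \T).
\end{equation}

If $G$ is a group of the same kind built from $\F_{n'}$, counting the elements of a large prime order in $(\ref{torus})$ gives $n \leq n'$. By symmetry, $n = n'$.

Finally, let $G_0$ be the Hantzsche--Wendt group. It is infinite, torsion-free and virtually abelian, and its abelianization is finite. For $G = G_0 \ast G_0$, we have $L(G) \cong L(\F_2)$ by \cite{Dy}, while $\Hom(G, \T)$ is finite. By $(\ref{torus})$, $L(\Gamma)$ is not stably isomorphic to $L(\F_2)$. By \cite{OAI}, this covers all the free group factors. \qed

\begin{thebibliography}{99}

\bibitem{BNW} F. Bassino, C. Nicaud \& P. Weil, {\it Generic properties of subgroups of free groups and finite presentations.} arXiv:1507.01088.

\bibitem{BF} M. Bestvina \& M. Feighn, {\it A combination theorem for negatively curved groups.} J. Differential Geom. {\bf 35} (1992), 85--101.

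\bibitem{BIP} R. Boutonnet, A. Ioana \& J. Peterson, {\it Properly proximal groups and their von Neumann algebras.} Ann. Sci. \'Ec. Norm. Sup\'er. {\bf 54} (2021), 445--482.

\bibitem{BO} N.P. Brown \& N. Ozawa, {\it ${\rm C^*}$-algebras and finite-dimensional approximations.} Graduate Studies in Mathematics {\bf 88}, Amer. Math. Soc., 2008.

\bibitem{CI} I. Chifan \& A. Ioana, {\it Amalgamated free product rigidity for group von Neumann algebras.} Adv. Math. {\bf 329} (2018), 819--850.

\bibitem{CIOS} I. Chifan, A. Ioana, D. Osin \& B. Sun, {\it Wreath-like products of groups and their von Neumann algebras I: ${\rm W^*}$-superrigidity.} Ann. of Math. {\bf 198} (2023), 1261--1303.

\bibitem{CS} I. Chifan \& T. Sinclair, {\it On the structural theory of ${\rm II_1}$ factors of negatively curved groups.} Ann. Sci. \'Ec. Norm. Sup\'er. {\bf 46} (2013), 1--33.

\bibitem{Dy} K. Dykema, {\it Free products of hyperfinite von Neumann algebras and free dimension.} Duke Math. J. {\bf 69} (1993), 97--119.

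\bibitem{GW} \L. Grabowski \& M. Wirth, {\it Von Neumann algebras of limit groups and free complementation.} arXiv:2612.29318.

\bibitem{GH} E. Guentner \& N. Higson, {\it Weak amenability of ${\rm CAT}(0)$-cubical groups.} Geom. Dedicata {\bf 148} (2010), 137--156.

\bibitem{Ha} U. Haagerup, {\it An example of a non nuclear ${\rm C^*}$-algebra, which has the metric approximation property.} Invent. Math. {\bf 50} (1979), 279--293.

\bibitem{dlH} P. de la Harpe, {\it Groupes hyperboliques, alg\`ebres d'op\'erateurs et un th\'eor\`eme de Jolissaint.} C. R. Acad. Sci. Paris S\'er. I {\bf 307} (1988), 771--774.

\bibitem{Ho} C. Houdayer, {\it Strongly solid group factors which are not interpolated free group factors.} Math. Ann. {\bf 346} (2010), 969--989.

\bibitem{IPV} A. Ioana, S. Popa \& S. Vaes, {\it A class of superrigid group von Neumann algebras.} Ann. of Math. {\bf 178} (2013), 231--286.

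\bibitem{Jo} P. Jolissaint, {\it Rapidly decreasing functions in reduced ${\rm C^*}$-algebras of groups.} Trans. Amer. Math. Soc. {\bf 317} (1990), 167--196.

\bibitem{Ju} K. Jung, {\it Strongly $1$-bounded von Neumann algebras.} Geom. Funct. Anal. {\bf 17} (2007), 1180--1200.

\bibitem{KM} O. Kharlampovich \& A. Myasnikov, {\it Hyperbolic groups and free constructions.} Trans. Amer. Math. Soc. {\bf 350} (1998), 571--613.

\bibitem{KV} A.S. Krogager \& S. Vaes, {\it A class of ${\rm II_1}$ factors with exactly two group measure space decompositions.} J. Math. Pures Appl. {\bf 108} (2017), 88--110.

\bibitem{KW} M. Kumar \& M. Wirth, {\it Coarse rigidity in von Neumann algebras via derivations.} arXiv:2609.26496.

\bibitem{OAI} OpenAI, {\it An isomorphism of the free group factors.} Preprint, September 2026, github.com/openai/math.

\bibitem{Oz} N. Ozawa, {\it Solid von Neumann algebras.} Acta Math. {\bf 192} (2004), 111--117.

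\bibitem{OP} N. Ozawa \& S. Popa, {\it On a class of ${\rm II_1}$ factors with at most one Cartan subalgebra.} Ann. of Math. {\bf 172} (2010), 713--749.

\bibitem{Pe} J. Peterson, {\it $L^2$-rigidity in von Neumann algebras.} Invent. Math. {\bf 175} (2009), 417--433.

\bibitem{Petz} D. Petz, {\it Quasi-entropies for states of a von Neumann algebra.} Publ. Res. Inst. Math. Sci. {\bf 21} (1985), 787--800.

\bibitem{PP} M. Pimsner \& S. Popa, {\it Entropy and index for subfactors.} Ann. Sci. \'Ec. Norm. Sup\'er. {\bf 19} (1986), 57--106.

\bibitem{PiV} M. Pimsner \& D.-V. Voiculescu, {\it $K$-groups of reduced crossed products by free groups.} J. Operator Theory {\bf 8} (1982), 131--156.

\bibitem{Pow} R.T. Powers, {\it Simplicity of the ${\rm C^*}$-algebra associated with the free group on two generators.} Duke Math. J. {\bf 42} (1975), 151--156.

\bibitem{Sh1} D. Shlyakhtenko, {\it On the ${\rm II_1}$ factors of Fuchsian groups.} arXiv:2609.11074.

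\bibitem{Sh2} D. Shlyakhtenko, {\it On the isomorphism of semicircular algebras: free complementation in free group factors.} arXiv:2610.19590v2.

\bibitem{We} A. Weil, {\it Remarks on the cohomology of groups.} Ann. of Math. {\bf 80} (1964), 149--157.

\bibitem{Wi} D.T. Wise, {\it The structure of groups with a quasiconvex hierarchy.} Annals of Mathematics Studies {\bf 209}, Princeton University Press, 2021.

\end{thebibliography}

\end{document}
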